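\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\hV}{\widehat V}
\newcommand{\negl}{\cO(\rho^{-\infty})}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Weyl points join all high bands of almost every crystal}
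\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In three dimensions two Bloch bands can touch conically, at a Weyl point, with no help from symmetry. Existence proofs for continuum operators have relied on specially designed symmetric models. We show that at high energy Weyl points are the rule. Take any smooth potential on $\RR^3$, periodic with respect to any lattice, and add an arbitrarily small smooth periodic Gaussian potential with suitable variances. We prove that almost surely (i) for \emph{every} sufficiently large $n$, the $n$-th and $(n+1)$-st bands of $-\Delta+V$ meet in at least $n^{5/3}$ Weyl points, and (ii) there are at least $cE^{9/2}$ Weyl points below energy $E$. In particular, only finitely many direct gaps are open. For these potentials this strengthens the Bethe--Sommerfeld theorem: high bands do not merely overlap, they touch.
\end{abstract}

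\maketitle

\section{Introduction}

Lyman and Weinstein \cite{LW} recently constructed twofold conical band degeneracies, or Weyl points, for a periodic Schr\"odinger operator on $\RR^3$. They start from a potential with body-centered cubic symmetry and add a weak magnetic potential adapted to it. This produces a pair of Weyl points, which they prove to be stable under small periodic perturbations. In this article we ask which bands of an ordinary crystal, with no symmetry and no magnetic field, are joined by Weyl points. The answer, for almost every potential, is that all but finitely many pairs of consecutive bands are joined, and by a rapidly growing number of points.

We first describe the problem and earlier work, and then state the results.

\subsection*{Band structure and direct gaps}
Let $\Lambda\subset\RR^3$ be a lattice, $\Gamma$ its dual lattice, and $\cB=\RR^3/\Gamma$. For a real, smooth, $\Lambda$-periodic potential $V$, the operator $-\Delta+V$ decomposes into the fibers
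\begin{equation}\label{eq:fiber}
H(k)_{\alpha\beta}=|k+\alpha|^2\delta_{\alpha\beta}+\hV(\alpha-\beta),\qquad \alpha,\beta\in\Gamma,\quad k\in\cB,
\end{equation}
acting on $\ell^2(\Gamma)$. Their eigenvalues $\mu_1(k)\le\mu_2(k)\le\cdots$ are the dispersion maps; see \cite{Kuc}.

The $n$-th \emph{direct gap} is open if $\mu_n(k)<\mu_{n+1}(k)$ for every $k$. This is much weaker than the presence of a gap in the spectrum. It is the condition under which the first $n$ bands form a vector bundle over $\cB$, and so it underlies Wannier functions, Chern numbers and single-band dynamics. The Bethe--Sommerfeld theorem \cite{DT,Skr,Par} says that in dimension at least two there are finitely many spectral gaps. Its proofs show that the \emph{ranges} of $\mu_n$ and $\mu_{n+1}$ overlap for large $n$. They do not decide whether the two surfaces ever meet.

\subsection*{Earlier work on conical degeneracies}
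Double eigenvalues of Hermitian matrices have codimension three \cite{vNW}. Isolated band contacts are therefore possible in a three-dimensional crystal without a center of inversion, as Herring observed \cite{Her}. The generic local form of such contacts is studied in \cite{AS,CdV,Dro}. There are also strong recent results on generic transversality for Laplacians \cite{GK} and on generic band edges \cite{TY}. Results of this kind restrict the singularities that may occur, but do not show that any do.

The existence theorems known to us for continuum operators begin with a degeneracy forced by symmetry. This is the case for Dirac points in honeycomb structures \cite{FW}, for threefold conical points \cite{GZZ}, and for the Weyl points of \cite{LW}. Each concerns a few distinguished bands.

\subsection*{Why contacts should abound at high energy}
When $V=0$ the dispersion surfaces are the paraboloids $|k+\alpha|^2$. Four of them meet above the circumcenter of each lattice tetrahedron. Up to translation, the number of tetrahedra of circumradius at most $\rho$ is of order $\rho^9$, while the number of bands below energy $\rho^2$ is of order $n=\rho^3$. Near a fourfold crossing the potential acts as a $4\times4$ Hermitian matrix. Depending on its off-diagonal entries, it either lifts the crossing completely or leaves Weyl points behind. One thus expects on the order of $n^2$ Weyl points between bands $n$ and $n+1$. Few-wave degeneracies are familiar in electron diffraction \cite{Ber}, and degeneracies of random matrix families have been counted in the physics literature \cite{WA}.

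\subsection{Summary of main results}
We use the notion of Weyl point from \cite{LW}.

\begin{definition}\label{def:weyl}
A pair $(k_W,E_W)\in\cB\times\RR$ is a \emph{Weyl point between bands $n$ and $n+1$} if $E_W$ is an eigenvalue of $H(k_W)$ of multiplicity two and, as $\kappa\to0$,
\[
\begin{aligned}
\mu_{n}(k_W+\kappa)&=E_W+v\cdot\kappa-|U\kappa|+\cO(|\kappa|^2),\\
\mu_{n+1}(k_W+\kappa)&=E_W+v\cdot\kappa+|U\kappa|+\cO(|\kappa|^2),
\end{aligned}
\]
for some $v\in\RR^3$ and some invertible real $3\times3$ matrix $U$. We write $\cW_n$ for the number of such points.
\end{definition}

\begin{definition}\label{def:random}
An \emph{admissible weight} is a nonincreasing function $w:[0,\infty)\to(0,\infty)$ such that, as $r\to\infty$,
\[
w(r)=\cO(r^{-N})\ \text{ for every }N,\qquad w(r)/w(2r)=\cO(r^{\varepsilon})\ \text{ for every }\varepsilon>0 .
\]
Given such a weight, and a real periodic $V_0$ with $\sum_\gamma|\hV_0(\gamma)|^2/w(|\gamma|)^2<\infty$, set
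\begin{equation}\label{eq:V}
V(x)=V_0(x)+\sum_{\gamma\in\Gamma\setminus\{0\}}w(|\gamma|)\,g_\gamma\,e^{i\gamma\cdot x}.
\end{equation}
The $g_\gamma$ are standard complex Gaussians, independent apart from the relation $g_{-\gamma}=\overline{g_\gamma}$.
\end{definition}

An example is $w(r)=t\exp(-\log^{3/2}(2+r))$ with any $t>0$. The potential \eqref{eq:V} is almost surely real, smooth and $\Lambda$-periodic. No smallness is assumed, and the lattice is arbitrary.

\subsection*{(I) All high bands touch (see Section \ref{sec:proofs})}

\begin{theorem}\label{thm:1}
Let $V$ be as in Definition \ref{def:random}. Almost surely there is $n_0$ such that
\[
\cW_n\ge n^{5/3}\qquad\text{for every } n\ge n_0 .
\]
\end{theorem}

Thus only finitely many direct gaps are open. No finite group of bands reaching above the $n_0$-th is separated from the rest, and no dispersion map $\mu_n$ with $n\ge n_0$ is differentiable everywhere. Each of these contacts is stable under small periodic perturbations, by \cite{LW}.

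\subsection*{(II) The number of Weyl points (see Section \ref{sec:proofs})}
On average over short ranges of $n$ we reach the order $n^2$ predicted above.

\begin{theorem}\label{thm:2}
There is $c>0$, depending only on $\Lambda$, with the following property. Let $V$ be as in Definition \ref{def:random}. Almost surely, for all large $n$,
\[
\sum_{n\le j\le n+n^{1/3}}\cW_j\ \ge\ c\,n^{7/3},
\]
and for all large $E$ there are at least $c\,E^{9/2}$ Weyl points of energy at most $E$.
\end{theorem}

\begin{corollary}\label{cor:dense}
For every real $V_0\in C^\infty(\RR^3/\Lambda)$ there is a smooth periodic Gaussian potential $W$ such that, for each $t>0$, the conclusions of both theorems hold almost surely for $V_0+tW$. In particular, they hold on a dense subset of $C^\infty(\RR^3/\Lambda;\RR)$.
\end{corollary}

\begin{proof}
Take $w(r)=r^{-s(r)}$ for $r\ge3$, and constant for $r\le 3$. Here $s\ge1$ is nondecreasing, tends to infinity, and is $1$-Lipschitz as a function of $\log\log r$. Then $\log(w(r)/w(2r))=\cO(\log\log r)$, so $tw$ is admissible. If $s$ grows slowly enough, then $|\hV_0(\gamma)|\le C|\gamma|^{-2}w(|\gamma|)$ for $\gamma\ne0$.
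\end{proof}

\begin{remark}[Scope]
Some hypothesis on $V$ is needed. If $V$ is even, the matrices \eqref{eq:fiber} are real and there are no Weyl points. We do not know whether \emph{every} potential has only finitely many open direct gaps. We prove no upper bound on $\cW_n$, and we expect that the exponent $5/3$ can be raised to $2$. Our Weyl points share their energy with a large Fermi surface, so the theorems concern band structure and do not produce semimetals.
\end{remark}

\subsection{Proof strategy and organization of the paper}
As in \cite{FW,LW}, the spectral problem is reduced to finite matrices by Schur complements. Two difficulties are new here. The band index must be prescribed exactly, although the counting function at energy $\rho^2$ fluctuates with $k$ by about $\rho$. Also, the fourfold crossings must be isolated from all other waves, on an arbitrary lattice. The proof has four steps.

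\begin{enumerate}[label={\bf\arabic*.}]
\item \emph{Reduction to the energy shell} (Section \ref{sec:shell}). Most plane waves near energy $\rho^2$ give rise to analytic \emph{sheets} that are close to the free paraboloids. The separation into resonant and nonresonant waves is classical; see \cite{FKT,Kar,Par}.
\item \emph{Crossings at a prescribed level} (Section \ref{sec:vertices}). Variance bounds for lattice points, which go back to Kendall \cite{Ken}, show that the $n$-th band is nearly flat on most small balls, whereas individual sheets are steep. A planar connectedness argument then produces many transversal crossings of four sheets at exactly the right level.
\item \emph{Removal of a fifth sheet} (Section \ref{sec:fifth}). The low Fourier modes of $V$ shift the sheets at second order. We show that this keeps every other sheet a polynomial distance away from each crossing.
\item \emph{Weyl points} (Section \ref{sec:weyl}). The four waves are coupled by six high Fourier modes, which are independent of everything used so far. With probability bounded below they leave a Weyl point between bands $n$ and $n+1$. A concentration inequality finishes the proof.
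\end{enumerate}
Standard tools are collected in Appendices \ref{app:A} and \ref{app:B}.

\subsection{Notation and conventions}\label{sec:notation}
Adding a constant to $V$ only shifts the energy. By the Cameron--Martin theorem \cite{Bog}, adding the rest of $V_0$ replaces the law of $V$ by an equivalent one. So we take $V_0=0$, and then $\hV(0)=0$. The events
\[
\Omega_M=\{|g_\gamma|\le M\log(2+|\gamma|)\text{ for all }\gamma\}
\]
exhaust the probability space up to a null set. We fix $M$ and work on $\Omega_M$, where $\|\hV\|_{\ell^1}\le C$.

\begin{itemize}
\item Given $n$, we define $\rho$, $R$ and $\delta$ by
\[
\tfrac{4\pi}{3}\rho^3=n|\cB|,\qquad R=\rho^{1/1000},\qquad \delta=R^{-47}.
\]
Throughout, $n$ is large and all estimates are uniform on $\Omega_M$.
\item Constants $C$ may depend on $\Lambda$, $w$ and $M$. Constants $c>0$ in counting statements depend only on $\Lambda$. The symbol $\negl$ means $\cO(\rho^{-N})$ for every $N$.
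\item $V^<$ is the part of $V$ with frequencies $|\gamma|\le2R$. Thus $\|\hV-\widehat{V^<}\|_{\ell^1}=\negl$.
\item For $\xi\in\CC^3$ we write $\xi^2=\xi\cdot\xi$. The number of negative eigenvalues of $T$ is $n_-(T)$, and $N(k,E)=n_-(H(k)-E)$.
\end{itemize}

There is $K=\rho^{o(1)}\ge1$ such that, for $0\le r\le3\rho$ and integers $j\ge1$,
\begin{equation}\label{eq:K}
w(r/j)\le K^{j-1}w(r),\qquad w(3\rho)\ge\rho^{-\log\rho},\qquad \sup_{|\theta|\ge r}|\hV(\theta)|\le Kw(r).
\end{equation}
The first two bounds follow by iterating the doubling condition on $w$. For the third, use $|g_\theta|\le C\log^2\rho$ when $|\theta|\le\rho^{\log\rho}$, and $|\hV(\theta)|\le C/|\theta|\le Cw(3\rho)$ otherwise.

\section{The Floquet--Bloch Problem Near a High Energy Shell}\label{sec:shell}

\subsection{Reduction to the shell}
Fix $k_0\in\RR^3$, and set
\[
\begin{gathered}
\cS=\{\alpha\in\Gamma: |(k_0+\alpha)^2-\rho^2|\le R\},\qquad N_{\rm in}=\#\{\alpha:(k_0+\alpha)^2<\rho^2-R\},\\
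\cU=\{(k,E)\in\CC^3\times\CC:\ |k-k_0|<2/\rho,\ |E-\rho^2|<R/4\}.
\end{gathered}
\]
Let $S(k,E)$ be the Schur complement of $H(k)-E$ onto $\ell^2(\cS)$. Let $S^<$ be the same object for $V^<$.

\begin{lemma}\label{lem:shell}
The matrix $S$ is analytic on $\cU$, and it has the following properties.
\begin{enumerate}[label=(\alph*)]
\item For real $(k,E)$, $N(k,E)=N_{\rm in}+n_-(S(k,E))$.
\item $S_{\alpha\beta}=((k+\alpha)^2-E)\delta_{\alpha\beta}+\hV(\alpha-\beta)+S'_{\alpha\beta}$, where $\|S'\|\le C/R$ and
\[
|S'_{\alpha\beta}|\le R^{-1/2}\,w(|\alpha-\beta|).
\]
\item $\|S-S^<\|=\negl$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\alpha\notin\cS$ we have $|(k+\alpha)^2-E|\ge R/2$ on $\cU$. Hence the block of $H(k)-E$ on $\Gamma\setminus\cS$ is inverted by a Neumann series, with inverse $\cO(1/R)$. For real $(k,E)$ this block has $N_{\rm in}$ negative eigenvalues. This gives (a), by Proposition \ref{prop:schur}, together with (c) and the norm bound in (b).

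The series expresses $S'_{\alpha\beta}$ as a sum over paths $\alpha=\alpha_0,\dots,\alpha_j=\beta$ with $j\ge2$ and with interior points outside $\cS$. A path contributes
\[
\pm\prod_{i=1}^j\hV(\alpha_{i-1}-\alpha_i)\prod_{i=1}^{j-1}\big((k+\alpha_i)^2-E\big)^{-1}.
\]
Let $r\le 3\rho$. The paths with $j$ steps, one of which has length at least $r/j$, contribute in total at most
\begin{equation}\label{eq:path}
jK^jw(r)\,(C/R)^{j-1}.
\end{equation}
To see this, estimate the long step by \eqref{eq:K} and sum freely over the other steps. Every path has such a step when $r=|\alpha-\beta|$. Summing over $j\ge2$ proves (b).
\end{proof}

\subsection{Sheets}
Call $\xi\in\CC^3$ \emph{$m$-nonresonant} if $|2\xi\cdot\theta+\theta^2|\ge m$ for all $\theta\in\Gamma$ with $0<|\theta|\le R$. On this finite set of $\theta$, let $D_\xi=\diag(2\xi\cdot\theta+\theta^2)$, and let $\hV$ also denote the matrix $\hV(\theta-\theta')$. Put
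\[
\Phi(\xi,z,u)=z^2\sum_{\theta,\theta'}\hV(-\theta)\big[(D_\xi+z\hV-u)^{-1}\big]_{\theta\theta'}\hV(\theta').
\]

\begin{lemma}\label{lem:u}
Let $m\ge R^{20}$, let $\xi$ be $m$-nonresonant, and let $|z|\le2R$. The equation $u=-\Phi(\xi,z,u)$ has a unique solution $u(\xi,z)$ with $|u|\le1$. It is analytic, is real for real $(\xi,z)$, and depends on $V$ only through $zV^<$. Moreover,
\begin{equation}\label{eq:ubounds}
|u|\le C|z|^2/m,\qquad|\nabla_\xi u|\le C|z|^2R/m^2,
\end{equation}
and as $z\to0$
\begin{equation}\label{eq:u2}
u(\xi,z)=z^2\sum_{\{\pm\theta\}}|\hV(\theta)|^2\,\frac{-2\theta^2}{|\theta|^4-4(\xi\cdot\theta)^2}+\cO(z^3),
\end{equation}
where the sum runs over pairs $\pm\theta$ with $0<|\theta|\le R$.
\end{lemma}

\begin{proof}
The inverse in $\Phi$ has norm at most $2/m$. So $-\Phi$ is a contraction of the unit disc, of size $C|z|^2/m$. All points within $m/(4R)$ of $\xi$ are $m/2$-nonresonant, so Cauchy's estimate gives the gradient bound. For \eqref{eq:u2}, replace the inverse by $D_\xi^{-1}$ and combine the terms $\theta$ and $-\theta$.
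\end{proof}

\begin{definition}
An index $\alpha\in\cS$ is \emph{regular} if $|2(k_0+\alpha)\cdot\theta+\theta^2|\ge R^{30}$ for all $\theta\in\Gamma$ with $0<|\theta|\le R^7$. Its \emph{sheet} is the function
\[
\lambda_\alpha(k)=(k+\alpha)^2+u(k+\alpha,1),\qquad |k-k_0|<2/\rho .
\]
The \emph{clusters} are the classes of the equivalence relation on $\cS$ generated by $|\alpha-\beta|\le R$.
\end{definition}

A regular index is at distance more than $R^7$ from all other points of $\cS$, so it is a cluster by itself. The other clusters consist of irregular indices, and we call them irregular. By \eqref{eq:ubounds},
\begin{equation}\label{eq:grad}
\nabla\lambda_\alpha(k)=2(k+\alpha)+\cO(R^{-59}).
\end{equation}

\begin{lemma}\label{lem:diag}
For regular $\alpha$ we have $S_{\alpha\alpha}=\zeta_\alpha\,(\lambda_\alpha(k)-E)+\negl$ on $\cU$, where $\zeta_\alpha=1+o(1)$ is analytic.
\end{lemma}

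\begin{proof}
By \eqref{eq:path} with $r=R$, the closed paths that leave the ball of radius $R$ about $\alpha$ contribute $\negl$. No point of this ball other than $\alpha$ lies in $\cS$. The remaining paths therefore give $-e-\Phi(\xi,1,e)$, where $\xi=k+\alpha$ and $e=E-\xi^2$. This expression vanishes at $e=u(\xi,1)$. Its derivative in $e$ is $-1+\cO(R^{-60})$ for $|e|\le2R$.
\end{proof}

\section{Locating Fourfold Crossings at a Prescribed Level}\label{sec:vertices}

\subsection{Good quasimomenta}
Let $e_1,e_2,e_3$ be an orthonormal basis of $\RR^3$, and set $e_4=-e_1$. Let $\chi_0=1$. For $i=1,\dots,4$, let $\chi_i$ be a nonzero smooth function on the unit sphere, with values in $[0,1]$, supported within $10^{-3}$ of $e_i$. Put
\[
N_i(k,E)=\sum_{(k+\alpha)^2<E}\chi_i\Big(\frac{k+\alpha}{|k+\alpha|}\Big),\qquad c_i=\frac{1}{2|\cB|}\int_{S^2}\chi_i ,
\]
with any fixed convention when $k+\alpha=0$. Thus $N_0$ is the counting function for $V=0$.

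\begin{lemma}\label{lem:good}
Outside a subset of $\cB$ of measure $o(1)$, the point $k_0$ has the following properties.
\begin{enumerate}[label=(G\arabic*)]
\item $|N_0(k_0,\rho^2)-n|\le\rho R^{1/2}$.
\item For real $(k,E)$ with $|k-k_0|\le1/\rho$ and $|E-\rho^2|\le R/4$, and for $0\le i\le4$,
\[
\begin{aligned}
N_0(k,\rho^2)&=N_0(k_0,\rho^2)+\cO(\rho\delta/R),\\
N_i(k,E)&=N_i(k,\rho^2)+c_i\rho(E-\rho^2)+\cO(\rho\delta/R).
\end{aligned}
\]
\item Every cluster has at most $R^5$ points, hence diameter at most $R^6$. At most $R^{46}$ indices in $\cS$ are irregular. For all but $R^{54}$ indices $\alpha\in\cS$, the point $k_0+\alpha$ is $R^{50}$-nonresonant.
\item $\sum_{\alpha\neq\beta\in\cS}|\alpha-\beta|^{-1}\le\rho R^3$.
\end{enumerate}
\end{lemma}

We call such $k_0$ \emph{good}. This notion does not involve $V$.

\begin{proof}
Let $\chi$ be bounded and compactly supported, and let $k$ be uniform on $\cB$. Then $\sum_\alpha\chi(k+\alpha)$ has mean $|\cB|^{-1}\int\chi$. By Parseval's identity its variance is $|\cB|^{-2}\sum_{m\in\Lambda\setminus\{0\}}|\widehat\chi(m)|^2$.

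By Lemma \ref{lem:fourier}, $N_0(k_0,\rho^2)$ has variance at most $C\rho^2$. Its mean is $n$, so Chebyshev's inequality gives (G1).

For fixed $k-k_0$ and $|E-\rho^2|\le R$, the same lemma shows that the two differences in (G2) have variance at most $C\rho R$. Their means are $0$ and $c_i\rho(E-\rho^2)+o(1)$. A deviation larger than $\rho\delta/R$ thus has probability at most $CR^{97}/\rho$. Take a net of mesh $\delta/(R\rho)$ in $k-k_0$ and $\delta/R$ in $E$. It has $\cO(R^{193})$ points, so (G2) holds on the whole net with probability $1-o(1)$.

Passing to a nearby point off the net changes $E$, and each relevant $(k+\alpha)^2$, by $\cO(\delta/R)$. By the estimate on the net with $i=0$, only $\cO(\rho\delta/R)$ terms enter or leave the sums. The change in the values of $\chi_i$ is negligible. This proves (G2).

A slab of width $d$ cuts from a sphere of radius $r$ an area at most $2\pi rd$. Hence, for $\gamma\ne0$,
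\begin{equation}\label{eq:slab}
\vol\{\xi\in\RR^3:\ |\xi^2-\rho^2|\le2R,\ |2\xi\cdot\gamma+\gamma^2|\le t\}\le CRt/|\gamma| .
\end{equation}
We sum this over $\gamma$ in four ways.
\begin{itemize}
\item With $t=2R$ and $|\gamma|\le R$: the mean number of points of $\cS$ in clusters of size at least two is at most $CR^4$.
\item With $t=R^{30}$ and $|\gamma|\le R^7$: the mean number of irregular indices is at most $CR^{45}$.
\item With $t=R^{50}$ and $|\gamma|\le R$: the mean number of indices that are not $R^{50}$-nonresonant is at most $CR^{53}$.
\item With $t=2R$, $|\gamma|\le3\rho$ and weight $1/|\gamma|$: the sum in (G4) has mean at most $C\rho R^2$.
\end{itemize}
Markov's inequality gives (G3) and (G4).
\end{proof}

\subsection{Windows free of resonant states}
For good $k_0$, define $E_0$ by
\[
N_0(k_0,\rho^2)+c_0\rho(E_0-\rho^2)=n .
\]
By (G1), $|E_0-\rho^2|\le CR^{1/2}$. For a cluster $\cC$, let $S_\cC$ be the corresponding principal block of $S$.

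\begin{definition}
A real point $k_1$ with $|k_1-k_0|\le1/(2\rho)$ is a \emph{center} if $S^<_\cC(k_1,E_0)$ has no eigenvalue in $[-200\delta,200\delta]$ for any irregular cluster $\cC$. The associated \emph{window} is the set of real $(k,E)$ with
\[
|k-k_1|\le10\delta/\rho,\qquad|E-E_0|\le10\delta .
\]
It comes with the data $k_0$, $\cS$ and $E_0$. The \emph{level} of a point of the window is
\[
\ell(k,E)=N_*+\#\{\alpha\text{ regular}:\lambda_\alpha(k)<E\},\qquad N_*=N_{\rm in}+\sum_{\cC\text{ irregular}}n_-\big(S^<_\cC(k_1,E_0)\big).
\]
\end{definition}

All of these objects depend on $V$ only through $V^<$.

\begin{lemma}\label{lem:windows}
There are at least $c(\rho/\delta)^3$ windows whose centers are $30\delta/\rho$-separated in $\cB$. Each window has the following properties.
\begin{enumerate}[label=(\alph*)]
\item For complex $(k,E)$ with $|k-k_1|\le20\delta/\rho$ and $|E-E_0|\le20\delta$, every irregular block satisfies $\|S_\cC^{-1}\|\le1/\delta$. At real points, $n_-(S_\cC)=n_-(S^<_\cC(k_1,E_0))$.
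\item In the window, $\ell(k,E)=n+c_0\rho(E-E_0)+\cO(\rho\delta/R)$.
\item For $i=1,\dots,4$ there is a set $\cA_i$ of at least $c\rho\delta$ regular indices $\alpha$ with
\[
\Big|\frac{k_1+\alpha}{\rho}-e_i\Big|\le2\cdot10^{-3},\qquad|\lambda_\alpha(k_1)-E_0|\le\delta,\qquad\sum_{\beta\in\cS\setminus\{\alpha\}}\frac1{|\alpha-\beta|}\le R^{51}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{lem:shell}(b) and Cauchy's estimate give
\begin{equation}\label{eq:dS}
\nabla_kS=\diag\big(2(k+\alpha)\big)+\cO(\rho/R),\qquad\partial_ES=-I+\cO(R^{-2})
\end{equation}
for $|k-k_0|\le1/\rho$ and $|E-\rho^2|\le R/8$. The same holds for $S^<$.

Let $\cC$ be an irregular cluster, and let $e$ be the direction of $k_0+\alpha$ for some $\alpha\in\cC$. The cluster has diameter at most $R^6$, so $e\cdot\nabla_kS^<_\cC\ge\rho$. Each ordered eigenvalue of $S_\cC^<(\cdot,E_0)$ therefore lies in $[-200\delta,200\delta]$ for a length at most $400\delta/\rho$ of any line parallel to $e$. There are at most $R^{46}$ such eigenvalues in all. So all but a fraction $CR^{46}\delta=C/R$ of the ball $|k_1-k_0|\le1/(2\rho)$ consists of centers.

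By Lemma \ref{lem:good} and Fubini's theorem, the points that are centers for some good $k_0$ fill at least half of $\cB$. A maximal $30\delta/\rho$-separated set of them has the stated size.

On the set in (a), $S^<_\cC$ varies by at most $100\delta$, by \eqref{eq:dS}. With Lemma \ref{lem:shell}(c), this proves (a).

By (G3) and \eqref{eq:ubounds}, all but $2R^{54}$ indices of $\cS$ are regular and satisfy $|\lambda_\alpha(k)-(k+\alpha)^2|\le R^{-49}$. By (G2), only $\cO(\rho\delta/R)$ indices have $|(k+\alpha)^2-E|\le R^{-49}$. Hence $\ell=N_0+\cO(\rho\delta/R)$, and (b) follows from (G2) and the definition of $E_0$.

For (c), (G2) provides $c\rho\delta$ indices in the $i$-th sector with $|(k_1+\alpha)^2-E_0|\le\delta/2$. Discard the $2R^{54}$ exceptions above. By (G4), at most $\rho R^{-48}=\rho\delta/R$ of the others violate the last inequality.
\end{proof}

\subsection{Vertices}

\begin{definition}\label{def:vertex}
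A \emph{vertex} of a window is a set $Q=\{a,b,c,d\}$ of regular indices, together with a point $(k_*,E_*)$ of the window, such that:
\begin{enumerate}[label=(\arabic*)]
\item $\lambda_\alpha(k_*)=E_*$ for all $\alpha\in Q$;
\item for some ordering of $Q$, the matrix $G$ with rows $b-a$, $c-a$, $d-a$ is invertible and $\|G^{-1}\|\le R^{56}$.
\end{enumerate}
Its level is $\ell(k_*,E_*)$.
\end{definition}

\begin{proposition}\label{prop:vertices}
Consider any window.
\begin{enumerate}[label=(\arabic*)]
\item Every pair $(a,b)\in\cA_1\times\cA_2$ belongs to a vertex of level at most $n-1$. If no fifth sheet passes through this vertex, its level is $n-2$ or $n-1$.
\item Every quadruple in $\cA_1\times\cdots\times\cA_4$ forms a vertex, of level $n+\cO(\rho\delta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $k=k_1+(\delta/\rho)y$, and let $y_1,y_2,y_3$ be the coordinates of $y$, with $y_4=-y_1$. For $\alpha\in\cA_i$ and $|y|\le10$, \eqref{eq:grad} gives
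\begin{equation}\label{eq:affine}
\delta^{-1}(\lambda_\alpha-E_0)=2y_i+o_\alpha+\epsilon_\alpha(y),\qquad|o_\alpha|\le1,\quad|\epsilon_\alpha|\le0.05,\quad|\nabla\epsilon_\alpha|\le0.005 .
\end{equation}
For a quadruple as in (2), the four functions \eqref{eq:affine} agree at some point with $|y|\le3$, by the contraction principle. Also $\|G^{-1}\|\le C/\rho$. Lemma \ref{lem:windows}(b) now gives (2).

We prove (1) in two steps.

\emph{Step 1 (A connected curve at level $n$).} By \eqref{eq:affine}, the set $\{\lambda_a=\lambda_b\}$ contains a graph $\Sigma$ over the rectangle $|y_1|\le2$, $|y_3|\le6$. On $\Sigma$ we have $|y|\le10$ and $|\lambda_a-E_0|\le6\delta$. For regular $c\notin\{a,b\}$ put $f_c=\lambda_c-\lambda_a$. Let $\phi$ be the $(n-N_*)$-th smallest of the numbers $f_c$; it is a continuous function on $\Sigma$.

On the side $y_1=-2$ we have $\lambda_a\le E_0-2\delta$, and on the side $y_1=2$ we have $\lambda_a\ge E_0+2\delta$. By Lemma \ref{lem:windows}(b),
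\[
\ell(k,E_0-\delta)<n<\ell(k,E_0+\delta).
\]
So $\phi$ is well defined, positive on the first side, and negative on the second. By Proposition \ref{prop:hex}, its zero set contains a compact connected set $Z$ that meets both sides $y_3=\pm6$.

At a point of $Z$, fewer than $n-N_*$ of the $f_c$ are negative, and at least $n-N_*$ are nonpositive. Hence $\ell(k,\lambda_a(k))\le n-1$ on $Z$. If exactly two of the $f_c$ vanish at the point, the level is at least $n-2$. It remains to find a point of $Z$ at which two of the $f_c$ vanish and condition (2) of Definition \ref{def:vertex} holds.

\emph{Step 2 (The curve has a corner).} Let $v_c$ be the projection of $c-a$ onto the plane $(b-a)^\perp$. Since $|b-a|\ge\rho$, the vector $c-a-v_c$ is a bounded multiple of $b-a$. Applying \eqref{eq:grad} to $\lambda_c-\lambda_a$ and to $\lambda_b-\lambda_a$, we obtain
\begin{equation}\label{eq:fc}
f_c(k')-f_c(k)=2v_c\cdot(k'-k)+\cO\big(R^{-59}|k'-k|\big),\qquad k,k'\in\Sigma .
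\end{equation}

The number $|v_c|$ is the distance from $c$ to the line through $a$ and $b$. For three points on a sphere of radius $\rho$, this distance is at least $|c-a||c-b|/(2\rho)$. The points $k_0+\cS$ lie within $R/\rho$ of such a sphere. Therefore $|v_c|\ge\frac18\min(|c-a|,|c-b|)$, and Lemma \ref{lem:windows}(c) gives
\begin{equation}\label{eq:sumv}
\sum_c|v_c|^{-1}\le16R^{51}.
\end{equation}

Call $c$ and $d$ \emph{transversal} if $|v_c\times v_d|>R^{-55}\max(|v_c|,|v_d|)$. In that case the $2\times2$ matrix with rows $v_c,v_d$ has inverse of norm at most $\sqrt2R^{55}$. It follows that $\|G^{-1}\|\le CR^{55}\le R^{56}$. Suppose, for contradiction, that no transversal pair has a common zero on $Z$.

Fix $c_0\in\cA_3$. By \eqref{eq:affine}, $\pm f_{c_0}\ge5\delta$ on the sides $y_3=\pm6$. So $f_{c_0}$ vanishes at some $k^0\in Z$. Let $k'\in Z$ lie on the side $y_3=6$.

The finitely many closed sets $Z\cap\{f_c=0\}$ cover the connected set $Z$. Hence there are distinct indices $c_0,\dots,c_j$, and points $k^1,\dots,k^{j+1}=k'$ in $Z$, such that $f_{c_i}$ vanishes at both $k^i$ and $k^{i+1}$. Consecutive indices are not transversal. So we can choose unit vectors $\nu_i=\pm v_{c_i}/|v_{c_i}|$ with
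\[
|\nu_i-\nu_{i-1}|\le2R^{-55}\big(|v_{c_i}|^{-1}+|v_{c_{i-1}}|^{-1}\big).
\]
By \eqref{eq:fc} we also have
\[
|\nu_i\cdot(k^{i+1}-k^i)|\le CR^{-59}|v_{c_i}|^{-1}\,\delta/\rho .
\]
By \eqref{eq:sumv}, the first bound gives $|\nu_j-\nu_0|=\cO(R^{-4})$. Summation by parts gives
\[
\nu_j\cdot(k'-k^0)=\sum_{i=0}^j\nu_i\cdot(k^{i+1}-k^i)+\sum_{i=1}^j(\nu_i-\nu_{i-1})\cdot(k^i-k^0)=\cO(R^{-4}\delta/\rho).
\]
Hence $\nu_0\cdot(k'-k^0)=\cO(R^{-4}\delta/\rho)$. Then \eqref{eq:fc} yields $f_{c_0}(k')=\cO(R^{-4}\delta)$, which contradicts $f_{c_0}(k')\ge5\delta$.
\end{proof}

\section{Separation of the Remaining Sheets}\label{sec:fifth}

For $V=0$, five lattice points may be cospherical or extremely close to it. We now show that the low Fourier modes of $V$ remove all such coincidences. Let $A$ be the absolute constant of Lemma \ref{lem:cartan}. Call a vertex \emph{isolated} if
\[
|\lambda_\alpha(k_*)-E_*|\ge\rho^{-A}\qquad\text{for every regular }\alpha\notin Q .
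\]

\begin{proposition}\label{prop:isolated}
Almost surely on $\Omega_M$, for all large $n$, every vertex of every window is isolated.
\end{proposition}

\begin{proof}
\emph{Step 1 (An analytic defect function).} Put $\gamma_0=0$. Consider tuples $(\gamma_1,\dots,\gamma_4)$ of distinct nonzero points of $\Gamma$ with $|\gamma_i|\le3\rho$. Assume that the matrix $G$ with rows $\gamma_1,\gamma_2,\gamma_3$ satisfies $\|G^{-1}\|\le R^{56}$. Let $\xi^0$ solve $2\xi^0\cdot\gamma_i+\gamma_i^2=0$ for $i=1,2,3$. Call the tuple \emph{relevant} if $|\xi^0|\le2\rho$ and the five points $\xi_i=\xi^0+\gamma_i$ are $R^{30}/2$-nonresonant. There are $\cO(\rho^{12})$ relevant tuples, and they do not depend on $V$.

For a relevant tuple and $|z|\le2R$, consider the equation
\begin{equation}\label{eq:fixed}
\xi=\xi^0-\tfrac12G^{-1}\big(u(\xi+\gamma_i,z)-u(\xi,z)\big)_{i=1}^3,\qquad|\xi-\xi^0|\le R^{29}/10 .
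\end{equation}
On this complex ball the points $\xi+\gamma_i$ are $R^{30}/4$-nonresonant. By \eqref{eq:ubounds}, the right side lies within $CR^{28}$ of $\xi^0$ and has Lipschitz constant $C/R$. So there is a unique solution $\xi(z)$, and it is analytic in $z$. Define
\[
F(z)=2\xi(z)\cdot\gamma_4+\gamma_4^2+u(\xi(z)+\gamma_4,z)-u(\xi(z),z).
\]
Then $|F|\le\rho^3$, and $F(z)$ depends on the potential only through $zV^<$.

Now take a vertex $\{a,b,c,d\}$, ordered as in Definition \ref{def:vertex}, and a fifth regular index $\alpha$. Put $(\gamma_1,\dots,\gamma_4)=(b-a,c-a,d-a,\alpha-a)$. The equations $\lambda_a=\lambda_b=\lambda_c=\lambda_d$ say that $k_*+a$ solves the equation in \eqref{eq:fixed} with $z=1$. In particular $|k_*+a-\xi^0|\le CR^{26}$. So the tuple is relevant, $k_*+a=\xi(1)$, and $\lambda_\alpha(k_*)-E_*=F(1)$.

It therefore suffices to prove, for each relevant tuple, that
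\begin{equation}\label{eq:goal}
\PP\big(\Omega_M\cap\{|F(1)|<\rho^{-A}\}\big)\le C\rho^{-17}.
\end{equation}
Indeed, the sum over tuples is then $\cO(\rho^{-5})=\cO(n^{-5/3})$, and the Borel--Cantelli lemma applies.

\emph{Step 2 (The second Taylor coefficient is not too small).} Let $\tau_0,\dots,\tau_4$ be the affine relation
\[
\sum\tau_i=0,\qquad\sum\tau_i\gamma_i=0,\qquad\tau_4=1 .
\]
Eliminating $\xi(z)\cdot\gamma_4$ by means of \eqref{eq:fixed}, we find
\[
F(z)=\sum_i\tau_i\gamma_i^2+\sum_i\tau_i\,u(\xi(z)+\gamma_i,z).
\]
By \eqref{eq:u2}, the coefficient of $z^2$ in $F$ is
\[
F_2=\sum_{\{\pm\theta\}}|\hV(\theta)|^2f(\theta),\qquad f(\theta)=\sum_{i=0}^4\frac{-2\tau_i\,\theta^2}{|\theta|^4-4(\xi_i\cdot\theta)^2}.
\]

Consider the quadratic form
\[
q(\theta)=\sum\tau_i(\xi_i\cdot\theta)^2=\sum\tau_i(\gamma_i\cdot\theta)^2 .
\]
We claim that $q\ne0$. Otherwise $\sum\tau_ip(\gamma_i)=0$ for every polynomial $p$ of degree at most two. Take for $p$ the product of two distinct barycentric coordinates of the tetrahedron $\gamma_0,\dots,\gamma_3$. We find that at most one barycentric coordinate of $\gamma_4$ is nonzero. Then $\gamma_4$ is one of $\gamma_0,\dots,\gamma_3$, which is false.

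By Cramer's rule the $\tau_i$ are rational, with a common denominator at most $C\rho^3$. In a fixed basis of $\Gamma$, the nonzero tensor $\sum\tau_i\gamma_i\otimes\gamma_i$ therefore has an entry of size at least $\rho^{-3}/C$. Hence $\|q\|\ge\rho^{-3}/C$.

Let $D(\theta)=\prod_i\big(|\theta|^4-4(\xi_i\cdot\theta)^2\big)$. Then $P=fD$ is a polynomial of degree at most $18$. As $|\theta|\to\infty$,
\[
f(\theta)=-8|\theta|^{-6}q(\theta)+\cO(|\theta|^{-6}),\qquad D(\theta)=|\theta|^{20}+\cO(|\theta|^{18}).
\]
So the homogeneous part of $P$ of degree $16$ is $-8|\theta|^{14}q(\theta)$.

Let $\Theta\subset\Gamma$ be the fixed set of points whose lattice coordinates lie in $\{1,\dots,19\}$. The maximum over $\Theta$ is a norm on polynomials of degree at most $18$. So $|P(\theta)|\ge\rho^{-3}/C$ for some $\theta\in\Theta$. Since $|D(\theta)|\le C\rho^{10}$, we get $|f(\theta)|\ge\rho^{-13}/C$. For this $\theta$, the variable $|\hV(\theta)|^2$ has a bounded density and is independent of the other terms of $F_2$. Therefore
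\begin{equation}\label{eq:F2}
\PP\big(|F_2|<\rho^{-30}\big)\le C\rho^{-17}.
\end{equation}

\emph{Step 3 (Dilating the potential).} Let $\mathbf g\in\RR^{d_0}$ be the Gaussian vector that determines $V^<$; here $d_0\le CR^3\le\rho$. Let $\mathcal E\subset\RR^{d_0}$ be the set on which the bounds defining $\Omega_M$ hold for these modes and $|F(1)|<\rho^{-A}$.

For $1\le z\le1+1/d_0$, the density of $z\mathbf g$ is at least $z^{-d_0}\ge e^{-1}$ times that of $\mathbf g$. Hence
\[
\PP(\mathbf g\in\mathcal E)\le e\,d_0\int_1^{1+1/d_0}\PP(z\mathbf g\in\mathcal E)\,dz .
\]
If $z\mathbf g\in\mathcal E$ with $z\ge1$, then $\mathbf g$ satisfies the same bounds, and its defect function has $|F(z)|<\rho^{-A}$. When $|F_2|\ge\rho^{-30}$, Lemma \ref{lem:cartan} shows that such $z$ form a set of measure at most $C\rho^{-18}$. By Fubini's theorem and \eqref{eq:F2},
\[
\PP(\mathbf g\in\mathcal E)\le Cd_0\rho^{-18}+C\rho^{-17}.
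\]
This proves \eqref{eq:goal}.
\end{proof}

\section{Weyl Points Arising from Isolated Vertices}\label{sec:weyl}

In Sections \ref{sec:four} and \ref{sec:cone} we fix an isolated vertex $(Q,k_*,E_*)$ of level $\ell$. We write $w_{\alpha\beta}=w(|\alpha-\beta|)$.

\subsection{Reduction to four waves}
Let
\[
\mathcal D=\{(k,E)\in\CC^3\times\CC:\ |k-k_*|<\rho^{-A-2},\ |E-E_*|<\rho^{-A-2}\}.
\]

\begin{lemma}\label{lem:four}\label{sec:four}
The Schur complement $T(k,E)$ of $H(k)-E$ onto $\ell^2(Q)$ is analytic on $\mathcal D$. At real points, $N(k,E)=\ell+n_-(T)$. For distinct $\alpha,\beta\in Q$,
\[
T_{\alpha\alpha}=\zeta_\alpha(\lambda_\alpha-E)+\negl,\qquad T_{\alpha\beta}=w_{\alpha\beta}\big(g_{\alpha-\beta}+\cO(R^{-1/2})\big).
\]
\end{lemma}

\begin{proof}
Write $S=B+Y$, where $B=\bigoplus_\cC S_\cC$ is the sum over all clusters. The matrix $Y$ is supported on $|\alpha-\beta|>R$. By Lemma \ref{lem:shell}(b) and \eqref{eq:K}, $|Y_{\alpha\beta}|\le2Kw(|\alpha-\beta|)$. So its absolute row and column sums are $\negl$.

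Let $Q'=\cS\setminus Q$, and let $B'$ be the restriction of $B$ to $Q'$. By isolation, Lemma \ref{lem:diag} and Lemma \ref{lem:windows}(a), $B'$ is invertible on $\mathcal D$ with $\|B'^{-1}\|\le4\rho^A$. Its blocks have size at most $R^5$, so the absolute row and column sums of $B'^{-1}$ are at most $\rho^{A+1}$. At real points $N_{\rm in}+n_-(B')=\ell$, and adding $Y$ to $B'$ does not change the inertia. This proves analyticity and the formula for $N$.

The Neumann series gives
\[
T=S_{QQ}+\sum_{j\ge2}(-1)^{j-1}Y_{QQ'}B'^{-1}\big(Y_{Q'Q'}B'^{-1}\big)^{j-2}Y_{Q'Q}.
\]
The sum is $\negl$. With Lemma \ref{lem:diag}, this gives the diagonal entries.

For $\alpha\ne\beta$ in $Q$ we have $r=|\alpha-\beta|>R^7$. The $j$-th term is a sum over paths with $j$ steps of $Y$ and $j-1$ steps of $B'^{-1}$. Each step of $B'^{-1}$ has length at most $R^6$. If $j\le R/2$, some step of $Y$ therefore has length at least $r/(2j)$. As in \eqref{eq:path}, the $j$-th term is then at most
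\[
2jK^{2j}\,w(r)\,\varepsilon^{j-1},\qquad\text{where }\varepsilon=\negl .
\]
The terms with $j>R/2$ add up to at most $\rho^{-R/2}$, which is less than $\rho^{-1}w(3\rho)$ by \eqref{eq:K}. So $T_{\alpha\beta}=S_{\alpha\beta}+\cO(\rho^{-1}w_{\alpha\beta})$, and Lemma \ref{lem:shell}(b) completes the proof.
\end{proof}

\subsection{Conical band structure near a vertex}\label{sec:cone}
The points of $Q$ are affinely independent. Their six differences are therefore distinct up to sign, and the corresponding $g_{\alpha-\beta}$ are independent.

\begin{proposition}\label{prop:weyl}
There is an absolute constant $p_0>0$ with the following property. For each $j\in\{0,1,2\}$ there is an event of probability at least $p_0$, determined by $Q$ and $j$, that involves only the six variables $g_{\alpha-\beta}$ with $\alpha,\beta\in Q$. If it occurs, then $H$ has a Weyl point between bands $\ell+j+1$ and $\ell+j+2$, within $\negl$ of $(k_*,E_*)$.
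\end{proposition}

\begin{proof}
\emph{Step 1 (Coordinates).} Put $x_\alpha=T_{\alpha\alpha}(k,E)$ for $\alpha\in Q$. By \eqref{eq:grad} and Definition \ref{def:vertex}(2), the Jacobian of $(\lambda_\alpha-E)_{\alpha\in Q}$ at $(k_*,E_*)$ has inverse of norm at most $C\rho R^{56}$. By Lemma \ref{lem:four} and Cauchy's estimates, the same holds for $x$. Also $x(k_*,E_*)=\negl$, and the second derivatives of $x$ are polynomially bounded on the half-size domain.

The inverse function theorem now makes $x$ an analytic coordinate system on a polydisc $|x_\alpha|<\rho^{-A'}$, for some absolute $A'$. Real points correspond to real points. Write $T_{\alpha\beta}=w_{\alpha\beta}t_{\alpha\beta}$ for $\alpha\ne\beta$. On the half-size polydisc,
\begin{equation}\label{eq:t}
t_{\alpha\beta}=g_{\alpha-\beta}+\cO(R^{-1/2}),\qquad|\nabla_xt_{\alpha\beta}|\le C\rho^{A'} .
\end{equation}

\emph{Step 2 (A nondegenerate double eigenvalue).} Relabel $Q=\{a,b,c,d\}$ so that
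\begin{equation}\label{eq:label}
w_{ab}w_{cd}\le w_{ac}w_{bd},\qquad w_{ab}w_{cd}\le w_{ad}w_{bc}.
\end{equation}
Choose signs $\epsilon_c,\epsilon_d\in\{\pm1\}$, exactly $j$ of them negative. Our event is that
\[
(g_{a-c},\ g_{c-b},\ g_{a-d},\ g_{d-b},\ g_{c-d},\ g_{a-b})\quad\text{lies within }r_0\text{ of}\quad(1,\ 1,\ 1,\ i,\ 0,\ \epsilon_c+i\epsilon_d).
\]
Here $r_0$ is a small absolute constant. Introduce the scales
\[
s_c=\frac{w_{ac}w_{bc}}{w_{ab}},\quad s_d=\frac{w_{ad}w_{bd}}{w_{ab}},\quad s_a=\frac{w_{ac}^2}{s_c}+\frac{w_{ad}^2}{s_d},\quad s_b=\frac{w_{bc}^2}{s_c}+\frac{w_{bd}^2}{s_d}.
\]
Each is a sum of at most two terms $w_{\alpha\beta}w_{\alpha\gamma}/w_{\beta\gamma}$. One of $|\alpha-\beta|$ and $|\alpha-\gamma|$ is at least $|\beta-\gamma|/2$, so such a term is at most $Kw(R^7)$. All four scales are therefore $\negl$. Use the real variables
\[
y_a=x_a/s_a,\qquad y_b=x_b/s_b,\qquad y_c=s_c/x_c,\qquad y_d=s_d/x_d,
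\]
restricted to $|y_a|,|y_b|\le2$ and $|y_c-\epsilon_c|,|y_d-\epsilon_d|\le\frac12$. By \eqref{eq:t}, $t_{\alpha\beta}=g_{\alpha-\beta}+o(1)$ in $C^1$ as a function of $y$.

By \eqref{eq:label}, $w_{cd}^2\le s_cs_d$. So for small $r_0$ the $\{c,d\}$ block of $T$ is invertible and has $j$ negative eigenvalues. Its inverse is
\[
\Big(1-\frac{|T_{cd}|^2}{x_cx_d}\Big)^{-1}\begin{pmatrix}1/x_c&-T_{cd}/(x_cx_d)\\-T_{dc}/(x_cx_d)&1/x_d\end{pmatrix}.
\]
Let $\mathcal M$ be the Schur complement of $T$ onto $\{a,b\}$. Substituting the inverse above, we obtain
\begin{align*}
\mathcal M_{ab}/w_{ab}&=(\epsilon_c-y_c)+i(\epsilon_d-y_d)+\mathrm{err},\\
\mathcal M_{aa}/s_a&=y_a-p\,y_c-(1-p)\,y_d+\mathrm{err},\\
\mathcal M_{bb}/s_b&=y_b-p'y_c-(1-p')\,y_d+\mathrm{err},
\end{align*}
where $p=w_{ac}^2/(s_cs_a)$ and $p'=w_{bc}^2/(s_cs_b)$ lie in $[0,1]$.

Each error is $\cO(r_0)+o(1)$ in $C^1$, with an absolute implied constant. To check this, consider the terms linear in $T_{cd}$. In the first line they carry the factors
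\[
\frac{w_{ac}w_{cd}w_{bd}}{s_cs_dw_{ab}}=\frac{w_{ab}w_{cd}}{w_{ad}w_{bc}}\le1,\qquad
\frac{w_{ad}w_{cd}w_{bc}}{s_cs_dw_{ab}}=\frac{w_{ab}w_{cd}}{w_{ac}w_{bd}}\le1 .
\]
In the second line they carry the factor
\[
\frac{2w_{ac}w_{ad}w_{cd}}{s_cs_ds_a}\le\frac{2w_{ac}w_{ad}}{s_a\sqrt{s_cs_d}}\le1,
\]
and the third line is similar.

Without the errors, the right sides define an affine isomorphism of $\RR^4$. Its inverse is uniformly bounded, and its zero lies at distance at least $\frac12$ from the boundary of our region. So for small $r_0$ and large $n$, the matrix $\mathcal M$ vanishes at a real point $(k_W,E_W)$ within $\negl$ of $(k_*,E_*)$. At this point its differential is an isomorphism from $\RR^4$ onto the Hermitian $2\times2$ matrices.

\emph{Step 3 (The cone).} The matrix $\mathcal M$ is the Schur complement of $H(k)-E$ onto $\ell^2(\{a,b\})$. By Proposition \ref{prop:schur}, $E_W$ is an eigenvalue of $H(k_W)$ of multiplicity two, and nearby
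\begin{equation}\label{eq:count}
N(k,E)=\ell+j+n_-(\mathcal M(k,E)).
\end{equation}
Moreover $\Pi=-\partial_E\mathcal M(k_W,E_W)$ is positive definite. Expanding in the Pauli matrices $\sigma=(\sigma_1,\sigma_2,\sigma_3)$, we have
\[
\Pi^{-1/2}\mathcal M(k_W+\kappa,E_W+e)\Pi^{-1/2}=(v\cdot\kappa-e)I+(U\kappa)\cdot\sigma+\cO(|\kappa|^2+e^2).
\]
The matrix $U$ is invertible because the differential of $\mathcal M$ is. The eigenvalues of the right side are $v\cdot\kappa-e\pm|U\kappa|+\cO(|\kappa|^2+e^2)$. By \eqref{eq:count}, the values of $e$ at which they change sign locate $\mu_{\ell+j+1}$ and $\mu_{\ell+j+2}$. This gives the expansions of Definition \ref{def:weyl}.
\end{proof}

\subsection{Counting the Weyl points}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Condition on $V^<$, and suppose that all vertices are isolated. By Proposition \ref{prop:isolated}, almost surely on $\Omega_M$ this holds for all large $n$.

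Take the windows of Lemma \ref{lem:windows}. A set $Q$ contains six pairs. So Proposition \ref{prop:vertices}(1) gives, in each window, at least $m=\lceil c(\rho\delta)^2\rceil$ vertices with distinct sets $Q$ and with level $n-2$ or $n-1$. Keep exactly $m$ of them in each window. The total number is
\[
X\ge c(\rho/\delta)^3(\rho\delta)^2=c\rho^5R^{47}.
\]
To each vertex attach the event of Proposition \ref{prop:weyl} with $j=n-1-\ell$.

There are only finitely many possible lists of such events, so the list can be chosen measurably in $V^<$. The events involve only frequencies $|\gamma|>R^7$, and these are independent of $V^<$. Let $\Xi$ be the number of events that occur. Its conditional mean is at least $p_0X$.

Let $\deg\gamma$ be the number of chosen vertices that have $\pm\gamma$ among their differences. Suppose such a vertex lies in the window with center $k_1$. Then every $k$ within $\delta/\rho$ of $k_1$ is congruent modulo $\Gamma$ to a point of the set \eqref{eq:slab} with $t=4R$. That set has volume at most $CR^2/|\gamma|\le CR^{-5}$. Hence at most $CR^{-5}(\rho/\delta)^3$ windows are involved, and $\deg\gamma\le CR^{-5}X$.

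Since $\sum_{\{\pm\gamma\}}\deg\gamma=6X$, Proposition \ref{prop:mcd} gives
\[
\PP\big(\Xi<p_0X/2\ \big|\ V^<\big)\le\exp(-R^5/C).
\]
This is summable in $n$. So, almost surely on $\Omega_M$, $\Xi\ge p_0X/2$ for all large $n$.

Each event that occurs yields a Weyl point between bands $n$ and $n+1$, and these points are distinct. Indeed, different windows are well separated. In one window, isolated vertices with different sets $Q$ are at least $\rho^{-A-2}$ apart, while each Weyl point lies within $\negl$ of its vertex. Thus $\cW_n\ge c\rho^5R^{47}\ge n^{5/3}$ for large $n$. Finally, let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Repeat the preceding argument with the vertices of Proposition \ref{prop:vertices}(2), taking $m=\lceil c(\rho\delta)^4\rceil$ and $j=0$. Now $X\ge c\rho^7\delta$. We conclude that, almost surely and for all large $n$,
\[
\sum_{|i-n|\le C_\Lambda\rho\delta}\cW_i\ge c\rho^7\delta ,
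\]
where $C_\Lambda$ depends only on $\Lambda$. The interval $[n,n+n^{1/3}]$ contains at least $c/\delta$ disjoint ranges of this form. This gives the first claim.

Summing it, we get $\sum_{i\le n}\cW_i\ge cn^3$. For large $n$ we have $\max_k\mu_n(k)\le2\rho^2$, by comparison with $V=0$. Since $n$ is proportional to $\rho^3$, the second claim follows.
\end{proof}

\appendix
\section{Preliminary Results}\label{app:A}

\begin{proposition}[Schur complement]\label{prop:schur}
Let $H$ be self-adjoint and bounded below, with compact resolvent. Write it in block form with respect to a finite-dimensional subspace of its domain and the orthogonal complement. Suppose that $H_{22}-E$ is invertible, and let
\[
S(E)=H_{11}-E-H_{12}(H_{22}-E)^{-1}H_{21}.
\]
For real $E$,
\[
\dim\ker(H-E)=\dim\ker S(E),\qquad n_-(H-E)=n_-(H_{22}-E)+n_-(S(E)),
\]
and $\partial_ES\le-I$. Taking Schur complements in two stages gives the same result as taking one.
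\end{proposition}

\begin{proof}
Block elimination makes $H-E$ congruent to $S(E)\oplus(H_{22}-E)$, and it can be performed in stages. Also $\partial_ES=-I-H_{12}(H_{22}-E)^{-2}H_{21}$.
\end{proof}

\begin{lemma}[Variance bounds]\label{lem:fourier}
Let $b$ be the indicator of the ball of radius $\rho$. Let $\chi(\xi)=\chi_i(\xi/|\xi|)\,\mathbf 1(r_1\le|\xi|<r_2)$, where $|r_1-\rho|,|r_2-\rho|\le R/\rho$. Let $|h|\le2/\rho$. Then, with sums over $m\in\Lambda\setminus\{0\}$,
\[
\sum|\widehat b(m)|^2\le C\rho^2,\qquad\sum|e^{ih\cdot m}-1|^2|\widehat b(m)|^2\le C\rho,\qquad\sum|\widehat\chi(m)|^2\le C\rho R .
\]
\end{lemma}

\begin{proof}
By stationary phase \cite[Section 7.7]{Hor}, for $|y|\ge1$,
\[
\int_{S^2}\chi_i(\omega)e^{-iy\cdot\omega}d\omega=|y|^{-1}\sum_\pm a_\pm(y/|y|)e^{\pm i|y|}+\cO(|y|^{-2}),
\]
with bounded $a_\pm$. Put $y=rm$ and integrate against $r^2dr$, either directly or after one integration by parts. This gives
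\[
|\widehat\chi(m)|\le C\min\big(R|m|^{-1},\ \rho|m|^{-2}\big).
\]
The explicit Fourier transform of the ball gives $|\widehat b(m)|\le C\rho|m|^{-2}$. Now use $|e^{ih\cdot m}-1|\le2\min(1,|m|/\rho)$ and sum over $m$.
\end{proof}

The next statement is a standard fact of plane topology. It follows, for example, from the Hex theorem \cite{Gal} by refining the grid and passing to a Hausdorff limit.

\begin{proposition}\label{prop:hex}
Let $\phi$ be continuous on a closed rectangle, positive on one side and negative on the opposite side. Then the zero set of $\phi$ contains a compact connected set that meets the other two sides.
\end{proposition}

\begin{proposition}[Bounded differences \cite{McD}]\label{prop:mcd}
Let $\Xi$ be a function of finitely many independent random variables. Suppose that changing the $i$-th variable changes $\Xi$ by at most $d_i$. Then, for $t>0$,
\[
\PP(\Xi\le\mathbb E\,\Xi-t)\le\exp\Big(-2t^2\Big/\sum_id_i^2\Big).
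\]
\end{proposition}

\section{Small Values of an Analytic Function}\label{app:B}

We need the following case of Cartan's estimate. The large radius of analyticity is what makes the loss polynomial.

\begin{lemma}\label{lem:cartan}
There are absolute constants $A$ and $C$ with the following property. Let $\rho$ be large and $R=\rho^{1/1000}$. Let $F$ be analytic with $|F|\le\rho^3$ on $|z|<2R$, and suppose that its coefficient of $z^2$ has modulus at least $\rho^{-30}$. Then
\[
\big|\{z\in[1,2]:|F(z)|<\rho^{-A}\}\big|\le C\rho^{-18}.
\]
\end{lemma}

\begin{proof}
By Cauchy's estimate there is $z_0$ with $|z_0|=1$ and $|F(z_0)|\ge\rho^{-30}$. Let $z_1,\dots,z_q$ be the zeros of $F$ in $|z-z_0|<R^{1/2}$, listed with multiplicity. Jensen's formula on the disc $|z-z_0|\le R$ gives $R^{q/2}\le\rho^{33}$. Hence $q\le q_0:=66000$.

Put $F_1=F/\prod(z-z_i)$. By the maximum principle $|F_1|\le\rho^3$ on that disc, and
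\[
|F_1(z_0)|\ge\rho^{-30}R^{-q/2}\ge\rho^{-63}.
\]
The function $\log(\rho^3/|F_1|)$ is nonnegative and harmonic on $|z-z_0|<R^{1/2}$. By Harnack's inequality, $|F_1|\ge\rho^{-70}$ on $[1,2]$.

If $z\in[1,2]$ is at distance at least $\rho^{-18}$ from every $z_i$, it follows that $|F(z)|\ge\rho^{-70-18q_0}$. Take $A=70+18q_0$ and $C=2q_0$.
\end{proof}

\end{document}
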